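\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\ii{\mathrm i}
\def\LL{\mathcal L}
\def\NN{\mathcal N}
\def\II{\mathcal I}
\def\eps{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\begin{document}

\title[The directed geodesic and particles with a mark]{Finite-dimensional
distributions of the directed geodesic\\ and\\ a particle model with a mark}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the joint law of the positions of the directed geodesic at any
finite number of times, together with its lengths up to these times. This
extends a formula of Liu for a single time. The computation rests on a
determinantal kernel for Brownian particles which push each other and keep
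track of their ancestors.
\vspace{0.3cm}\\
{\sc R\'esum\'e.} Nous calculons la loi jointe des positions de la
g\'eod\'esique dirig\'ee en un nombre fini quelconque d'instants et de ses
longueurs jusqu'\`a ces instants, ce qui \'etend une formule de Liu pour un
seul instant. Le calcul repose sur un noyau d\'eterminantal pour des particules
browniennes qui se poussent et gardent la trace de leurs anc\^etres.
\end{abstract}
\maketitle

\section{Particle model}

Let $B_1,\dots,B_n$ be independent standard Brownian motions. A path from
$(s,i)$ to $(t,j)$ is given by times $s=s_{i-1}\le s_i\le\dots\le s_j=t$. It
follows line $k$ during $[s_{k-1},s_k]$, and its weight is
$\sum_k(B_k(s_k)-B_k(s_{k-1}))$. We write $G_{s,t}(i,j)$ for the largest
weight of such a path. Let $W=\{y\in\R^n:y_1<\dots<y_n\}$. Under $\P_y$, for
$y\in\bar W$, we consider $n$ particles with positions
\begin{equation}\label{X}
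X_j(t)=\max_{i\le j}\big(y_i+G_{0,t}(i,j)\big).
\end{equation}
Equivalently, $X_1=y_1+B_1$, and $X_j$ is driven by $B_j$ and pushed to the
right whenever it touches $X_{j-1}$. The process $X$ is Markovian.

By Fubini's theorem, for almost every $y$ the maximum in (\ref{X}) is almost
surely attained at a single index. We denote it by $\rho_t(j)$ and call it the
\emph{ancestor} of $j$. The descendants of the first $k$ particles are
separated from the other particles by a \emph{mark}. The mark moves up each
time the two particles that it separates touch.

Now start all the particles at $0$, and let $\pi$ be a path of largest weight
from $(0,1)$ to $(T,n)$. The line $\pi(t)$ that it follows at time $t$ is the
ancestor at time $t$ of the last particle at time $T$. Its weight up to time
$t$ is $X_{\pi(t)}(t)$.

Dauvergne, Ortmann and Vir\'ag \cite{DOV} constructed the scaling limit of this
model. It is the directed landscape $\LL$, a random continuous function of two
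space-time points. It has an almost surely unique geodesic $\Pi:[0,1]\to\R$
from $(0,0)$ to $(0,1)$, called the \emph{directed geodesic}. We use the
following form of theorems 1.5 and 1.8 of \cite{DOV}, obtained by Brownian
scaling. Take $T=N$ and $n=N+1$. Then, in law and jointly for finitely many
$t\in(0,1]$,
\begin{equation}\label{DOV}
\Big(\frac{Nt-\pi(Nt)}{2N^{2/3}},\
\frac{X_{\pi(Nt)}(Nt)-Nt-\pi(Nt)}{N^{1/3}}\Big)
\longrightarrow\big(\Pi(t),\,\LL(0,0;\Pi(t),t)\big).
\end{equation}

\section{Results}

We write $[dz]$ for $dz/2\pi\ii$. Vertical lines are oriented upwards, and
circles counterclockwise unless we say otherwise.

Fix $m\ge2$ and $0=t_0<t_1<\dots<t_m=1$. For $x\in\R^{m-1}$ and $h\in\R^m$,
with $x_0=x_m=h_0=0$, let
$$f_r(z)=\exp\big(-t_rz^3/3+x_rz^2+h_rz\big),\qquad 0\le r\le m.$$
Choose $c\ge1$ larger than all the ratios $|x_s-x_r|/(t_s-t_r)$, $r<s$. For
$r\ne s$ in $\{0,\dots,m\}$, let $\Gamma_{rs}$ be the line $\re z=-c-m+s$ if
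$r<s$, and the line $\re z=c+s$ if $r>s$. We denote by $\Gamma$ their disjoint
union. A point of $\Gamma$ is a triple $\eta=(r,s,z)$ with $z\in\Gamma_{rs}$,
and we call $r$ its \emph{tail} and $s$ its \emph{head}.

Given $\theta_1,\dots,\theta_{m-1}\in\C^*$ and
$\xi_2,\dots,\xi_{m-1}\in\ii\R$, we put $\theta_0=\theta_m=1$ and
$$\mu_0=\mu_{m+1}=0,\qquad\mu_1=\mu_m=1,\qquad
\mu_r(z)=z-\xi_r\quad(2\le r\le m-1).$$
We define a complex measure and a kernel on $\Gamma$ by
\begin{align*}
\omega(d\eta)&=\frac{f_s(z)}{f_r(z)}
\Big(\frac{1}{\theta_s\mu_s(z)}\ \text{ if }r<s,\quad
\frac{1}{\mu_{s+1}(z)}\ \text{ if }r>s\Big)[dz],\\
K(\eta,\eta')&=1_{\{s=r'\}}\,\frac{\mu_{s+1}(z)-\theta_s\mu_s(z)}{z-z'},
\qquad\eta'=(r',s',z').
\end{align*}
Group the coordinates of $\C^{2m-2}$ into pairs numbered $1,\dots,m-1$. Let
$U(\eta)$ be the row vector whose pair number $s$ is $(z,1)$, and $V(\eta)$ the
column vector whose pair number $r$ is $(1,z)$. All their other coordinates are
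zero. In particular $U(\eta)=0$ if $s\in\{0,m\}$, and $V(\eta)=0$ if
$r\in\{0,m\}$. We consider the bordered Fredholm determinant
\begin{equation}\label{D}
D=\sum_{k\ge0}\frac1{k!}\int_{\Gamma^k}\det
\begin{pmatrix}
(K(\eta_i,\eta_j))_{i,j\le k}&(U(\eta_i))_{i\le k}\\
(V(\eta_j))_{j\le k}&0
\end{pmatrix}\prod_{i=1}^k\omega(d\eta_i),
\end{equation}
and its residue
$$\II=\oint_{|\theta_1|=1}\!\!\dots\oint_{|\theta_{m-1}|=1}
D\,\prod_{r=1}^{m-1}[d\theta_r].$$
Our main result gives all the finite-dimensional distributions of the directed
geodesic.

\begin{theo}\label{main}
The random vector
$$\big(\Pi(t_1),\dots,\Pi(t_{m-1}),\ \LL(0,0;\Pi(t_1),t_1),\dots,
\LL(0,0;\Pi(t_m),t_m)\big)$$
has the density
$$p(x,h)=2^{m-1}\int_{(\ii\R)^{m-2}}\II\ \prod_{r=2}^{m-1}[d\xi_r].$$
The series (\ref{D}) and this last integral converge absolutely.
\end{theo}

The same formula holds before the limit. Let $0<T_1<\dots<T_m$, let
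$1\le b_1\le\dots\le b_m=n$ be integers, let $H\in\R^m$, and put
$T_0=b_0=H_0=0$. Let $L_1,\dots,L_m$ be vertical lines in $\{\re w<-1\}$,
numbered from left to right. Let $C_0,\dots,C_{m-1}$ be circles centred at $0$
with decreasing radii smaller than $1$. We define $D_n$ and $\II_n$ as $D$ and
$\II$, writing $w$ for the variable, with the following changes:
\begin{itemize}
\item $f_r$ is replaced by $e_r(w)=w^{b_r}\exp(H_rw+T_rw^2/2)$;
\item $\Gamma_{rs}$ is $L_s$ if $r<s$, and $C_s$ oriented clockwise if $r>s$;
\item $\mu_r(w)=w-\zeta_r$ with $|\zeta_r|=1$, for $2\le r\le m-1$;
\item the pairs in $U$ and $V$ are $(-1-1/w,\,1)$ and $(1,\,w+1)$.
\end{itemize}

\begin{theo}\label{finite}
If $\pi$ is a path of largest weight from $(0,1)$ to $(T_m,n)$, then
$$\P_0\big(\pi(T_r)=b_r,\ X_{b_r}(T_r)\in dH_r,\ 1\le r\le m\big)
=p_n(b,H)\,dH,$$
where $p_n(b,H)=\oint\II_n\prod_{r=2}^{m-1}[d\zeta_r]$ and each $\zeta_r$ runs
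clockwise along the unit circle.
\end{theo}

The closest earlier result is due to Liu \cite{LiuGeo}. He found the law of the
geodesic at one time, jointly with the two lengths, which is the case $m=2$ of
theorem \ref{main}. The law of the endpoint of a point-to-line geodesic had
been computed in \cite{MQR,Schehr}. Several times have been studied for a
geodesic conditioned to be very long, which is asymptotically a Brownian bridge
\cite{GHZ}. Multi-time formulas exist for the heights at deterministic points
\cite{Joh,JR,LiuMulti,LiaoLiu}, but they do not record where the geodesic goes.
To our knowledge, no formula was available for the directed geodesic at two or
more times. The obstacle appears at $m=3$: between two observation times, one
needs the law of the whole particle system jointly with an ancestor.

We take our method from Defosseux's study of particles with a wall \cite{Def}.
There the kernel of a blocking and pushing system is a determinant made of
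successive derivatives and primitives of a single function, and determinants
are composed by the Cauchy--Binet identity. Such kernels go back to Sch\"utz
\cite{Schutz} and Warren \cite{Warren}. Here there is no wall, and the
exceptional boundary condition sits at the mark and moves with it. The mark is
a competition interface in the sense of \cite{FP}. We encode it by one
auxiliary variable $\zeta$, as the nested Bethe ansatz does for a second class
particle \cite{Cantini,dGMW}. The integrations by parts and the counting
variables $\theta_r$ in proposition \ref{glue} follow Johansson and Rahman
\cite{Joh,JR}.

\section{Consequences}

The law of the geodesic alone is obtained by integrating out the lengths.

\begin{prop}
For every Borel set $A\subset\R^{m-1}$,
$$\P\big((\Pi(t_1),\dots,\Pi(t_{m-1}))\in A\big)
=\int_A\int_{\R^m}p(x,h)\,dh\,dx.$$
The function $p$ is real analytic. Hence the law in theorem \ref{main} is
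equivalent to the Lebesgue measure on $\R^{2m-1}$.
\end{prop}

Indeed, the bounds of lemma \ref{bounds} below are uniform for $(x,h)$ in a
complex neighbourhood of any real point, and a nonzero analytic function
vanishes only on a null set.

The terms of the series are explicit. Consider for instance the configurations
made of one point $u_r\in\Gamma_{r-1,r}$ and one point $v_r\in\Gamma_{r,r-1}$
for each $r=1,\dots,m$. The integrals in $\theta$ and $\xi$ are then single
residues, and these configurations contribute to $p$ the quantity
$$2^{m-1}\int\frac{\prod_{r=1}^{m-1}(v_{r+1}-u_r)(v_r-u_{r+1})}
{\prod_{r=1}^m(v_r-u_r)}
\prod_{r=1}^m\frac{f_r(u_r)f_{r-1}(v_r)}{f_{r-1}(u_r)f_r(v_r)}[du_r][dv_r].$$

\section{Proofs}

Proposition \ref{kernel} gives the kernel of the particles with an ancestor.
Propositions \ref{glue}, \ref{deform} and \ref{fredholm} turn it into theorem
\ref{finite}. Theorem \ref{main} then follows from proposition \ref{limit}. We
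begin with two elementary lemmas.

\begin{lem}\label{residue}
Let $P$ and $Q$ be disjoint finite sets of nonzero variables, let
$d\in\{1,2\}$, and put
$$g=\Res_{\zeta=0}\ \zeta^{-d}\,
\frac{\prod_{w\in P}(1-w/\zeta)}{\prod_{w\in Q}(1-w/\zeta)}.$$
Then $g$ is a Laurent polynomial, and a polynomial in the variables of $P$. Its
pole at $0$ in a variable of $Q$, if there is one, has order at most
$|P|-|Q|+d$.
\end{lem}
\begin{proof}
The first assertion follows from $(1-w/\zeta)^{-1}=-\sum_{k\ge1}(\zeta/w)^k$.
When the variables of $Q$ are distinct, $g$ is a constant minus the sum of the
residues at the points of $Q$. Let one variable $w\in Q$ tend to $0$. The
residue at $\zeta=w$ is $O(w^{|Q|-|P|-d})$, and the others stay bounded.
\end{proof}

Fix $y\in W$ and $1\le k\le n$. A path from $(0,i)$ to $(s,j)$ is called
optimal if $y_i$ plus its weight equals $X_j(s)$. Initial portions of optimal
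paths are optimal. We say that $(s,j)$ is \emph{low} if some optimal path to it
starts on a line $i\le k$. The mark $\kappa(s)$ is the largest $j$ such that
$(s,j)$ is low.

\begin{lem}\label{mark}
The point $(s,j)$ is low if and only if $j\le\kappa(s)$. The process $\kappa$
starts at $k$ and is adapted, nondecreasing and right-continuous. If
$\kappa(s)<n$ then $X_{\kappa(s)}(s)<X_{\kappa(s)+1}(s)$. At a jump time,
$X_{\kappa(s-)}(s)=\dots=X_{\kappa(s)}(s)$.
\end{lem}
\begin{proof}
Let $(s,j)$ be low, and let $s'\ge s$ and $j'\le j$. An optimal path to
$(s',j')$ which starts above line $k$ must meet an optimal path to $(s,j)$
which starts on a line $i\le k$. Exchanging their initial portions shows that
$(s',j')$ is low. By continuity, the times at which $(s,j)$ is low therefore
form a set $[\tau_j,\infty)$, possibly empty. The $\tau_j$ are nondecreasing in
$j$, and positive exactly for $j>k$. This gives the first two assertions.

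If $(s,j-1)$ is low and $X_{j-1}(s)=X_j(s)$, then $(s,j)$ is low, which gives
the third. Finally let $j>k$ and $\tau_j<\infty$. An optimal path to
$(\tau_j,j)$ from a line $i\le k$ enters line $j$ at a low point, hence at time
$\tau_j$. So $X_{j-1}(\tau_j)=X_j(\tau_j)$.
\end{proof}

We recall Warren's formula \cite{Warren}. For $y\in\bar W$ and $t>0$, the law
of $X(t)$ under $\P_y$ has the density
\begin{equation}\label{warren}
\det\Big(\int w^{j-i}e^{w(y'_j-y_i)+tw^2/2}[dw]\Big)_{1\le i,j\le n},
\qquad y'\in W,
\end{equation}
where $w$ runs along a vertical line to the right of $0$. From now on
$\delta>0$ is fixed, and unspecified contours are vertical lines in
$\{\re w>\delta\}$. For a function $\mu$ and $1\le a,b\le n$, we put
$$\mathsf r_i(w)=\begin{cases}
w^{-i}&i<a,\\ w^{1-a}&i=a,\\ w^{-i}\mu(w)&i>a,\end{cases}
\qquad
\mathsf c_j(w)=\begin{cases}
w^j&j<b,\\ w^j/\mu(w)&j\ge b.\end{cases}$$

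\begin{prop}\label{kernel}
For almost every $y\in W$, and with $\mu(w)=1-w/\zeta$,
\begin{multline}\label{anc}
\P_y\big(X(t)\in dy',\ \rho_t(b)=a\big)\\
=-\oint_{|\zeta|=\delta}\frac{[d\zeta]}{\zeta^2}
\det\Big(\int\mathsf r_i(w)\mathsf c_j(w)e^{w(y'_j-y_i)+tw^2/2}[dw]\Big)\,dy'.
\end{multline}
Moreover, with $\mu=1$,
\begin{equation}\label{last}
\P_y\big(X_n(t)\in dH,\ \rho_t(n)=a\big)
=\det\Big(\int\mathsf r_i(w)w^{j-1}e^{w(H-y_i)+tw^2/2}[dw]\Big)\,dH.
\end{equation}
\end{prop}
\begin{proof}
For $0\le k\le n$, let
$$q^k_t(y,y')=\oint_{|\zeta|=\delta}\frac{[d\zeta]}{\zeta}
\det\Big(\int w^{j-i}\mu(w)^{1_{\{i>k\}}-1_{\{j\ge b\}}}
e^{w(y'_j-y_i)+tw^2/2}[dw]\Big).$$
We claim that $q^k_t(y,\cdot)$ is the density of $X(t)$ on the event
$\{\rho_t(b)>k\}$. Formula (\ref{anc}) follows by taking $q^{a-1}_t-q^a_t$. The
two determinants differ only in row $a$, and
$w^{-a}(\mu(w)-1)=-w^{1-a}/\zeta$.

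Let $\varphi$ be smooth with compact support in $W$, and let
$u_k(t,y)=\int q^k_t(y,y')\varphi(y')\,dy'$. Expanding the determinant gives
$$u_k(t,y)=\sum_{\sigma}\sgn\sigma\int A_\sigma(w)
\Big(\int\varphi(y')e^{\sum_iw_iy'_{\sigma(i)}}dy'\Big)
\prod_ie^{-w_iy_i+tw_i^2/2}[dw_i],$$
where
$$A_\sigma(w)=\prod_iw_i^{\sigma(i)-i}\ \Res_{\zeta=0}\ \frac1\zeta\,
\frac{\prod_{i>k}(1-w_i/\zeta)}{\prod_{\sigma(i)\ge b}(1-w_i/\zeta)}$$
is a Laurent polynomial. For $k=0$ the residue is $1$, so the claim is
(\ref{warren}). Let now $k\ge1$.

The Laplace transform of $\varphi$ decreases rapidly on vertical lines. So
$u_k$ is smooth on $[0,\infty)\times\R^n$, its derivatives grow at most
exponentially in $y$, and $\partial_tu_k=\frac12\Delta u_k$. On the hyperplane
$y_i=y_{i+1}$ we have
\begin{equation}\label{bc}
\partial_{y_{i+1}}u_k=0\quad\text{if }i\ne k,\qquad
u_k=u_{k+1}\quad\text{if }i=k.
\end{equation}
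Indeed, in the first case the derivative of row $i+1$ is the opposite of row
$i$. In the second case the two determinants differ only in row $k+1$, and the
difference of these rows is $-1/\zeta$ times row $k$.

Next we compute $u_k(0,y)$ for $y\in\bar W$. For the identity permutation,
$A_\sigma=1_{\{k<b\}}$. For any other $\sigma$, let $i$ be the smallest index
which is not fixed, so that $\sigma(i)>i$ and $\sigma^{-1}(i)>i$. After
cancelling common factors, the variable $w_i$ is in the denominator only if
$i\le k$ and $\sigma(i)\ge b$. In that case lemma \ref{residue}, with $d=1$ and
$|P|-|Q|=b-1-k$, bounds the order of the pole of the residue at $w_i=0$ by
$b-k\le\sigma(i)-i$. So $A_\sigma$ is always a polynomial in $w_i$.

The distribution $\int w^le^{wv}[dw]$ is supported by $\{v=0\}$ if $l\ge0$, and
by $\{v\ge0\}$ if $l<0$. At $t=0$ the term of $\sigma$ is therefore a
distribution in $y'$ supported by the set where
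$$y'_{\sigma(i)}=y_i\le y_{\sigma^{-1}(i)}\le y'_i.$$
This set does not meet $W$. Hence $u_k(0,y)=1_{\{k<b\}}\varphi(y)$.

Consider $u_{\kappa(s)}(t-s,X(s))$ for $0\le s\le t$. By lemma \ref{mark} and
the second relation in (\ref{bc}), it is continuous at the finitely many jumps
of $\kappa$. Between jumps we apply It\^o's formula. The push on $X_{i+1}$ acts
only when $X_i=X_{i+1}$, which forces $i\ne\kappa(s)$, so it contributes
nothing by the first relation. We get a local martingale, which is a martingale
because $\sup_{s\le t}|X(s)|$ has Gaussian tails. Thus
$$u_k(t,y)=\E_y\big[\varphi(X(t))1_{\{\kappa(t)<b\}}\big].$$
Since $\{\kappa(t)<b\}=\{\rho_t(b)>k\}$ and $X(t)\in W$ almost surely, the
claim is proved.

For (\ref{last}), integrate (\ref{warren}) over $y'_n\in(y'_{n-1},H)$, then
over $y'_{n-1}\in(y'_{n-2},H)$, and so on. Each lower endpoint gives two equal
columns, so
$$\P_y(X_n(t)\le H)=\det\Big(\int w^{j-i-1}e^{w(H-y_i)+tw^2/2}[dw]\Big).$$
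By (\ref{X}), $X_n(t)$ is Lipschitz in $y$, with
$\partial_{y_a}X_n(t)=1_{\{\rho_t(n)=a\}}$. The required density is therefore
$-\partial_{y_a}\P_y(X_n(t)\le H)$.
\end{proof}

Until the end of the proof of proposition \ref{fredholm}, we take
$\mu_r(w)=1-w/\zeta_r$ for $2\le r\le m-1$, and still $\mu_1=\mu_m=1$. For
$1\le r\le m-1$, we introduce an indeterminate $\gamma_r$ and three kernels,
labelled $-$, $\circ$ and $+$:
\begin{align*}
k_r^-(w,w')&=\frac{w'}{w(w-w')},&&\re w>\re w',\\
k_r^\circ(w,w')&=\frac{\gamma_r\,w'}{\theta_r\mu_r(w)},\\
k_r^+(w,w')&=\frac{w\,\mu_{r+1}(w')}{\theta_r\mu_r(w)\,w'(w'-w)},
&&\re w<\re w'.
\end{align*}
Let $M$ be the $n\times n$ matrix
$$M_{ij}=\sum_{l\in\{-,\circ,+\}^{m-1}}\int w_1^{-i}\,w_m^{j-1-n}
\prod_{r=1}^{m-1}k_r^{l_r}(w_r,w_{r+1})
\prod_{r=1}^m\frac{e_r(w_r)}{e_{r-1}(w_r)}[dw_r],$$
where in each term the lines are ordered as the labels require. We denote by
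$\mathrm{co}(M)$ the coefficient of
$\prod_{r=1}^{m-1}\gamma_r\theta_r^{b_r-n-1}$ in $\det M$.

\begin{prop}\label{glue}
The probability in theorem \ref{finite} has the density
\begin{equation}\label{glued}
\oint_{|\zeta_r|=\delta}\mathrm{co}(M)
\prod_{r=2}^{m-1}\frac{-[d\zeta_r]}{\zeta_r^2}.
\end{equation}
\end{prop}
\begin{proof}
The vector $X(T_{r-1})$ has a density and is independent of the later Brownian
increments. So ancestors between times $T_{r-1}$ and $T_r$ are almost surely
unique. We have $\pi(T_r)=b_r$ for all $r$ if and only if, for $2\le r\le m$,
the ancestor of $b_r$ over this interval is $b_{r-1}$. By the Markov property,
the density is the integral of a product of $m$ kernels. The first is
(\ref{warren}) with $y=0$, the last is (\ref{last}), and the others are
(\ref{anc}). For $r=1,\dots,m-1$ in turn, we integrate over $y=X(T_r)$ with
$y_{b_r}=H_r$ fixed.

Fix the $\zeta$'s and write $b=b_r$. At step $r$ we integrate a product of two
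determinants. The variable $y_j$ occurs in one column of the first, through
$\mathsf c_j(w)e^{wy_j}$, and in one row of the second, through
$\mathsf r_j(w')e^{-w'y_j}$. Here $\mathsf c_j$ is formed with $\mu_r$, and
$\mathsf r_j$ with $\mu_{r+1}$ and $a=b$. The lines of $w$ and $w'$ can be
placed anywhere to the right of $\delta$. So the product decreases
exponentially as $y_j\to\pm\infty$, uniformly in the $\zeta$'s, and Fubini's
theorem applies.

For $j\ne b$, say that $y_j$ has exponent $l$ if the powers attached to it are
$w^l$ and $w'^{-l}$. Initially $l=j$. Let $j\le b-2$, and suppose that
$y_{j-1},y_j,y_{j+1}$ have exponents $l,l,l+1$, the first condition being void
if $j=1$. An integration by parts in $y_j$ raises its exponent to $l+1$. The
boundary terms carry the powers $w^l$ and $w'^{-l-1}$. So they vanish, because
the first determinant has two equal columns at $y_j=y_{j-1}$, and the second
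has two equal rows at $y_j=y_{j+1}$.

Apply this for $j=1,\dots,b-2$, then for $j=1,\dots,b-3$, and so on. All the
variables $y_j$ with $j<b$ end with exponent $b-1$. In the same way, starting
from $j=n$, we lower to $b+1$ the exponents of all the variables with $j>b$.

The integrand is now symmetric in each of these two groups. We use the
Cauchy--Binet identity
$$\det\Big(\int\phi_i\psi_j\,d\lambda\Big)
=\frac1{n!}\int\det(\phi_i(y_j))\det(\psi_i(y_j))\prod_jd\lambda(y_j),$$
where $\lambda$ is the Lebesgue measure on $(-\infty,H_r)$, plus a mass
$\gamma_r/\theta_r$ at $H_r$, plus $1/\theta_r$ times the Lebesgue measure on
$(H_r,\infty)$. Our integral is the coefficient of $\gamma_r\theta_r^{b-n-1}$.
The three parts of $\lambda$ give $(w/w')^be^{H_r(w-w')}$ times $k_r^-$,
$k_r^\circ$ and $k_r^+$ respectively. The result is a determinant of the form
needed at step $r+1$, and the last step gives $\det M$.
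\end{proof}

We now move the contours to the left. Let $|\zeta_r|=1$ and
$\nu_r=\mu_{r+1}/(\theta_r\mu_r)$, and let $C$ be a small circle around $0$.
Starting from $F_1(w)=w^{-i}$, we define for $1\le r\le m-1$
\begin{equation}\label{rec}
\begin{gathered}
F_{r+1}=F_r+\frac{J_r}{e_r},\qquad
J_r(w')=\int_{L_r\cup C}\frac{(\nu_r-1)e_rF_r}{w'-w}[dw]+\alpha_r+\beta_rw',\\
\alpha_r=-\int_{L_r\cup C}\frac{e_rF_r}{w}[dw],\qquad
\beta_r=\gamma_r\int_{L_r\cup C}\frac{e_rF_r}{\theta_r\mu_r}[dw].
\end{gathered}
\end{equation}
Here $w'$ is to the right of $L_r$ and outside $C$. We put
$\tilde M_{ij}=\int_{L_m\cup C}e_mF_m\,w^{j-1-n}[dw]$.

\begin{prop}\label{deform}
Expression (\ref{glued}) is unchanged if $M$ is replaced by $\tilde M$ and the
circles $|\zeta_r|=\delta$ by $|\zeta_r|=1$.
\end{prop}
\begin{proof}
Expand $\det M$. A term of $\mathrm{co}(M)$ is a product of $n$ labelled chains
$(w_1,\dots,w_m)$. At each $r$, exactly $b_r-1$ of the chains have label $-$,
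one has label $\circ$, and $n-b_r$ have label $+$.

Fix such a term and $2\le r\le m-1$. Let $P$ be the set of the variables $w_r$
whose chain has label $+$ at $r-1$ and label $-$ at $r$. Let $Q$ be the set of
those whose chain has label $-$ or $\circ$ at $r-1$, and label $\circ$ or $+$
at $r$. The factors $\mu_r$ cancel for the other chains, and
$|P|-|Q|=b_r-b_{r-1}-1$. So, up to its sign, the integral in $\zeta_r$ is the
Laurent polynomial $g_r$ of lemma \ref{residue}, with $d=2$.

Move all the lines into $\{\re w<-1\}$, starting with the leftmost and keeping
their order. Each leaves behind a circle around $0$, of radius smaller than
$1$. These circles are nested, and a line further to the left leaves a smaller
circle.

Let $\tilde g_r$ be defined as $g_r$, but by an integral over $|\zeta_r|=1$. If
all the variables of $Q$ are on their lines, then $\tilde g_r=g_r$. Suppose
that some $w_r\in Q$ is on its circle. By the definition of $Q$, the poles
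$w_{r-1}$ and $w_{r+1}$, when present, are outside this circle. The integrand
without $g_r$ is thus holomorphic inside the circle, and it vanishes at $0$ to
order at least $b_r-b_{r-1}+1$. By lemma \ref{residue}, the pole of $g_r$ has
at most this order, and $\tilde g_r$ is holomorphic for $|w_r|<1$. So the
integral in $w_r$ is zero with either factor.

We may therefore replace $g_r$ by $\tilde g_r$, one $r$ at a time. Summing the
terms back gives (\ref{glued}) with $|\zeta_r|=1$, and with the deformed
contours in $M$.

Now integrate $w_1,w_2,\dots$ successively. For the label $-$, we move the line
and the circle of $w_r$ across those of $w_{r+1}$, so that they are placed as
for the label $+$. The residue gives the term $F_r$ of (\ref{rec}). The
remaining kernels add up to
$$k_r^-+k_r^\circ+k_r^+=\frac{\nu_r(w)-1}{w'-w}-\frac1w
+\frac{\chi(w')}{\theta_r\mu_r(w)},\qquad\chi(w')=\gamma_rw'-\frac1{w'}.$$
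The last term adds to the matrix a term $(a_i\,a'_j)$ of rank one, where $a$
does not depend on $\chi$ and $a'$ is linear in $\chi$. So the determinant is
affine in $\chi$. Its coefficient of $\gamma_r$ does not change if we take
$\chi(w')=\gamma_rw'$, and this gives (\ref{rec}).
\end{proof}

The next lemma exchanges an initial condition for a final one. Let $\mathcal V$
be a finite-dimensional space and $\mathcal H$ a Hilbert space. Consider the
system
\begin{equation}\label{system}
\phi_{r+1}=\mathsf S_r\phi_r+\mathsf E_rv\quad(1\le r\le m),\qquad
v=\NN v+\sum_r\mathsf A_r\phi_r,
\end{equation}
with $\phi_r\in\mathcal V$ and $v\in\mathcal H$. The operators are bounded, the
$\mathsf S_r$ are invertible and $\NN$ is trace class. For a given $v$, solve
the first equations with $\phi_1=0$, and call $\NN_+v$ the right-hand side of
the last equation. Define $\NN_-v$ likewise with the condition $\phi_{m+1}=0$.

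\begin{lem}\label{linear}
If $\NN_+$ is nilpotent, then the map $\phi_1\mapsto\phi_{m+1}$ defined by
(\ref{system}) has determinant $\det(I-\NN_-)\prod_r\det\mathsf S_r$.
\end{lem}
\begin{proof}
With $\mathsf S=\mathsf S_m\cdots\mathsf S_1$, the system reads
$\phi_{m+1}=\mathsf S\phi_1+\mathsf Ev$ and $v=\NN_+v+\mathsf A\phi_1$, for
some operators $\mathsf E$ and $\mathsf A$ of finite rank. The map is
$\mathsf S+\mathsf E(I-\NN_+)^{-1}\mathsf A$, and
$\NN_-=\NN_+-\mathsf A\mathsf S^{-1}\mathsf E$. We conclude by the identity
$\det(I+YZ)=\det(I+ZY)$, since $\det(I-\NN_+)=1$.
\end{proof}

\begin{prop}\label{fredholm}
The coefficient of $\gamma_1\cdots\gamma_{m-1}$ in $\det\tilde M$ is
$D_n\prod_{r=1}^{m-1}\theta_r^{b_r-n}$, where $D_n$ is formed with
$\mu_r(w)=1-w/\zeta_r$.
\end{prop}
\begin{proof}
Let $\mathcal V$ be the space of germs at $0$ with a pole of order at most $n$,
modulo holomorphic germs. We write $\{\cdot\}_-$ for the principal part at $0$.
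We complete (\ref{rec}) by
$$J_0=F_1,\qquad J_m(w')=\int_{L_m}\frac{e_mF_m}{w-w'}[dw],\qquad
F_{m+1}=F_m+\frac{J_m}{e_m},$$
and we denote by $\phi_r\in\mathcal V$ the class of $F_r$. Then $\tilde M_{ij}$
is the coefficient of $w^{n-j}$ in $e_mF_{m+1}$. Multiplication by $w^{-n}e_m$
is unitriangular on $\mathcal V$, so $\det\tilde M$ is the determinant of
$\phi_1\mapsto\phi_{m+1}$.

On $L_r$, the function $F_r$ equals $\psi_r=\sum_{q<r}J_q/e_q$. Since
$b_r\ge1$, the integrals over $C$ in (\ref{rec}) depend only on $\phi_r$. We
have $J_0=\{\phi_1\}_-$ and, for $1\le r\le m-1$,
\begin{equation}\label{J}
J_r(w')=\int_{L_r}\frac{(\nu_r-1)e_r\psi_r}{w'-w}[dw]
+\{(\nu_r-1)e_r\phi_r\}_-(w')+\alpha_r+\beta_rw'.
\end{equation}

This is a system of the form (\ref{system}). The vector $v$ consists of the
numbers $\alpha_r,\beta_r$ and of the restrictions of $J_q$ to
$\Gamma_{qs}=L_s$ for $q<s$, which we view in $L^2(|\omega|)$. The operators
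$\mathsf S_r$ are $\mathsf S_m=I$ and
$$\mathsf S_r\phi=\phi+\{(\nu_r-1)e_r\phi\}_-/e_r,\qquad r<m.$$
This map fixes the germs with a pole of order at most $b_r$. It multiplies the
leading coefficient of the other germs by $\nu_r(0)=1/\theta_r$. Hence
$\det\mathsf S_r=\theta_r^{b_r-n}$.

The operator $\NN_+$ is strictly triangular for the order
$J_0,(\alpha_1,\beta_1),J_1,\dots$, so it is nilpotent. All the kernels met
below are trace class. Indeed $|\omega|$ has Gaussian tails, and $1/(w-w')$
factors into two Hilbert--Schmidt kernels by Cauchy's formula on a contour
separating $w$ from $w'$. So lemma \ref{linear} applies, and it remains to
compute $I-\NN_-$.

Fix $v$ and impose $\phi_{m+1}=0$. Then $\phi_{r+1}=-\sum_{q>r}J_q/e_q$, where
the germs $J_q$ are given by (\ref{J}) and by the definition of $J_m$. Let
$\Lambda_r$ be equal to $e_r\psi_r/(\theta_r\mu_r)$ on $L_r$, and to
$e_r\phi_{r+1}/\mu_{r+1}$ on $C_r$. For a function $g$, put
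$$\langle g\rangle_r=\int_{L_r\cup C_r}g\Lambda_r[dw]
=\sum_{q\ne r}\int_{\Gamma_{qr}}g\,J_q\,d\omega.$$
The line is absent for $r=0$ and the circle for $r=m$. The clockwise
orientation of $\Gamma_{qr}$ for $q>r$ absorbs the sign of $\phi_{r+1}$.

For $1\le r\le m-1$, formula (\ref{J}) gives
$\{e_r\phi_{r+1}\}_-=\{\nu_re_r\phi_r\}_-$. As $\nu_r$ is holomorphic and
nonzero in the open unit disc, $e_r\phi_r$ and $\theta_r\mu_r\Lambda_r$ have
the same principal part. So the components of $v-\NN_-v$ along $J_r$ and
$\beta_r$ are
\begin{gather}
J_r(w')+\Big\langle\frac{\mu_{r+1}-\theta_r\mu_r}{w-w'}\Big\rangle_r
-\alpha_r-\beta_rw',\label{eqJ}\\
\beta_r-\gamma_r\langle1\rangle_r.\label{eqbeta}
\end{gather}
With our conventions, and without $\alpha_r$ and $\beta_r$, the vanishing of
(\ref{eqJ}) for $r=0$ and $r=m$ is the definition of $J_0$ and $J_m$.

For the component along $\alpha_r$, we use $\phi_r=\phi_{r+1}-J_r/e_r$. By
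(\ref{J}), the constant Laurent coefficient of $J_r$ is
$\alpha_r-\int_{L_r}(\nu_r-1)e_r\psi_r\,[dw]/w$. So this component is
\begin{equation}\label{eqalpha}
\alpha_r+\int_{L_r}\frac{e_r\psi_r}{w}[dw]+\oint_{C_r}\frac{e_r\phi_r}{w}[dw]
=\Big\langle\frac{\mu_{r+1}}{w}\Big\rangle_r.
\end{equation}
Note that $\alpha_r$ has disappeared from it.

Let us add as new unknowns the restrictions of $J_q$ to $\Gamma_{qs}=C_s$, for
$q>s$. They are determined by the vanishing of (\ref{eqJ}), from $v$ and from
those with a larger index $q$. Their diagonal block is thus unitriangular. By
Schur's complement formula, $\det(I-\NN_-)$ is the determinant of the operator
given by (\ref{eqJ}), (\ref{eqbeta}) and (\ref{eqalpha}) on
$L^2(\Gamma,|\omega|)\oplus\C^{2m-2}$.

Taking the coefficient of $\gamma_r$ replaces (\ref{eqbeta}) by
$-\langle1\rangle_r$. The block indexed by the $\alpha$'s and $\beta$'s is then
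zero. Since $\mu_{r+1}/w-1/w$ is constant, a row operation turns
(\ref{eqalpha}) into $\langle1+1/w\rangle_r$. We change the signs of these two
rows and of the two columns of $\alpha_r$ and $\beta_r$. A column operation
then replaces $\beta_rw'$ by $\beta_r(w'+1)$. Up to a transposition, the
operator is now $I+K$ bordered by $U$ and $V$ with a zero corner. Its Fredholm
expansion is $D_n$.
\end{proof}

We need some simple properties of the series. After a permutation of its rows
and columns, the matrix in (\ref{D}) splits into blocks indexed by
$s=0,\dots,m$. Block $s$ has a row for each point with head $s$ and a column
for each point with tail $s$. If $1\le s\le m-1$, it also has two border rows
and two border columns. So the determinant vanishes unless, for every $s$, the
same number $k_s$ of points have head $s$ and tail $s$. For $1\le s\le m-1$,
each nonzero term of the determinant of block $s$ contains exactly $k_s-2$
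entries of $K$.

\begin{lem}\label{bounds}
\begin{enumerate}
\item $D$ and $D_n$ converge absolutely and are holomorphic in
$\theta\in(\C^*)^{m-1}$. They do not change if each $f_r$, or each $e_r$, is
multiplied by a nonzero constant.
\item If $\mu_r$ is multiplied by $a_r\in\C^*$ for $2\le r\le m-1$, then $\II$
and $\II_n$ are multiplied by $\prod_ra_r^{-2}$.
\item We have $|\II|\le A\prod_r(1+|\xi_r|)^{-2}$, with $A$ independent of
$\xi$.
\end{enumerate}
\end{lem}
\begin{proof}
By the choice of $c$, we have $|f_s/f_r|\le Ae^{-a|z|^2}$ on $\Gamma_{rs}$ for
some $A,a>0$. Moreover $|z-z'|\ge1$ whenever the head of $\eta$ is the tail of
$\eta'$. The entries of the matrix are thus $O((1+|z|)(1+|z'|))$. By Hadamard's
inequality, the $k$-th term of (\ref{D}) is at most $A_1^{k+1}k^{k/2}/k!$,
locally uniformly in $\theta$. The same argument applies to $D_n$. Constant
factors in the $f_r$ cancel because heads and tails are balanced. This proves
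(1).

For (2), put $a_1=a_m=1$ and multiply $\theta_s$ by $a_{s+1}/a_s$, for
$1\le s\le m-1$. At points with head $s$, the measure $\omega$ is divided by
$a_{s+1}$ and the kernel $K$ is multiplied by $a_{s+1}$. So $D$ is multiplied
by $\prod_sa_{s+1}^{-2}$. The Jacobian of the change of variables in $\theta$
is $1$, and the radii of the circles are irrelevant by (1).

For (3), we use (2) to replace $\mu_r$ by
$\tilde\mu_r=(z-\xi_r)/(1+|\xi_r|)$. Since $|z-\xi_r|\ge1$, both
$|\tilde\mu_r(z)|$ and $1/|\tilde\mu_r(z)|$ are at most $2+|z|$. Hadamard's
bound is then uniform in $\xi$ for $|\theta_r|=1$.
\end{proof}

Theorem \ref{finite} follows. By proposition \ref{fredholm},
$\mathrm{co}(\tilde M)$ is $\II_n$ formed with $\mu_r=1-w/\zeta_r$. By lemma
\ref{bounds}, this is $\prod_r\zeta_r^2$ times $\II_n$ formed with
$\mu_r=w-\zeta_r$. Inserting this in proposition \ref{deform} cancels the
factors $\zeta_r^{-2}$, and the signs reverse the orientation of the circles.

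The last proposition is a local limit theorem for the geodesic.

\begin{prop}\label{limit}
Let $n=N+1$, $\eps=N^{-1/3}$ and $T_r=Nt_r$. Let
$b_r=\lfloor Nt_r-2N^{2/3}x_r\rfloor$ for $1\le r<m$, and
$H_r=T_r+b_r+N^{1/3}h_r$ for $1\le r\le m$. Then
$$2^{m-1}\eps^{2-3m}\,p_n(b,H)\longrightarrow p(x,h)$$
as $N\to\infty$, and the left-hand side is bounded uniformly in large $N$ on
compact sets of $(x,h)$.
\end{prop}
\begin{proof}
Fix a compact set, and a number $c$ which is admissible on it. Let $L_s$ be the
line $\re w=-1-\eps(c+m-s)$, and let $C_s$ have radius $1-\eps(c+s)$. We put
$w=-1+\eps z$ and $\zeta_r=-1+\eps\xi_r$. A clockwise circle passes upwards
near $-1$. So the contours of $z$ and $\xi_r$ converge locally, with their
orientations, to $\Gamma_{rs}$ and $\ii\R$. We still have $|z-\xi_r|\ge1$, and
$|z-z'|\ge1$ in the kernel.

We count the powers of $\eps$. By lemma \ref{bounds}, replacing $w-\zeta_r$ by
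$z-\xi_r$ produces $\eps^{-2}$, and $d\zeta_r$ produces $\eps$. In a term with
$k$ points, the measure produces $\eps^k$, and the $k-2(m-1)$ entries of $K$
produce $\eps^{2(m-1)-k}$. The pairs in $U$ and $V$ become
$(\eps z/(1-\eps z),1)$ and $(1,\eps z)$, which produces $\eps^{2(m-1)}$. The
total is $\eps^{4(m-1)-(m-2)}=\eps^{3m-2}$.

By lemma \ref{bounds}, we may replace $e_r(w)$ by $e_r(w)/e_r(-1)$. For $r<s$,
let $d=b_s-b_r$ and $T=T_s-T_r$. The ratio $e_s/e_r$ becomes $e^{\Phi}$, where
$$\Phi(w)=d\,\big(\log(-w)+w+1\big)+T(w+1)^2/2+N^{1/3}(h_s-h_r)(w+1).$$
We have $d=T-2N^{2/3}(x_s-x_r)+O(1)$. By Taylor's formula, $e^{\Phi}$ converges
to $f_s(z)/f_r(z)$, uniformly for bounded $z$.

On $L_s$, write $w=-R+\ii u$ with $R=1+c'\eps$ and $c'\ge c$. Then
$$\re\Phi(w)-\Phi(-R)=\frac d2\log\Big(1+\frac{u^2}{R^2}\Big)-\frac{Tu^2}2
\le-N^{2/3}u^2\big(c'(t_s-t_r)+x_s-x_r+o(1)\big).$$
On $C_r$, write $w=-Re^{\ii u}$ with $R=1-c'\eps$ and $c'\ge c$, and let
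$\chi=1-\cos u=|w+R|^2/2R^2$. Then
\begin{align*}
\re\Phi(w)-\Phi(-R)
&=R\chi\big(d+T-2TR+N^{1/3}(h_s-h_r)\big)+TR^2\chi^2\\
&\ge2N^{2/3}R\chi\big(c'(t_s-t_r)-(x_s-x_r)+o(1)\big).
\end{align*}
Hence $|e^{\Phi}|$ on $L_s$ and $|e^{-\Phi}|$ on $C_r$ are at most
$Ae^{-a|z|^2}$, uniformly in large $N$ and on the compact set. Also
$|1-\eps z|\ge1/2$ on all the contours.

The proof of lemma \ref{bounds} now bounds the $k$-th term, after integration
in $\theta$, by
$$A_1^{k+1}\frac{k^{k/2}}{k!}\prod_r(1+|\xi_r|)^{-2},$$
uniformly in $N$. We parametrise the circles by arc length from their leftmost
points and conclude by dominated convergence.
\end{proof}

Finally, consider the vector on the left of (\ref{DOV}) at times
$t_1,\dots,t_m$, without the deterministic last position. Its $m-1$ positions
lie on lattices of mesh $\eps^2/2$, and $dH=\eps^{-m}dh$. So, by theorem
\ref{finite} and proposition \ref{limit}, the expectation of a continuous
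compactly supported function $\varphi$ of this vector converges to
$\int\varphi\,p$. By (\ref{DOV}), it also converges to the expectation of
$\varphi$ at the vector of theorem \ref{main}. This proves that theorem. It
also shows that the continuous function $p$ does not depend on the choice
of $c$.

\section{Concluding remarks}

The first and last time intervals need no mark. On the first, all the particles
have the same ancestor. On the last, the ancestor is detected by a derivative
of a distribution function. This is why there are $m-2$ variables $\xi_r$, and
none in the case treated in \cite{LiuGeo}. For $m=2$, our density and Liu's
describe the same law, but we have not matched the two series term by term. We
have not carried out the integration in $h$ either.

The only probabilistic input in proposition \ref{kernel} is the pair of
boundary conditions (\ref{bc}). They involve two neighbouring rows of a
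determinant, so one may hope to combine them with the reflected kernel of
\cite{Def}. This would give the law of the ancestral lines of particles with a
wall.

\end{document}
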